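\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ntt}[thm]{}
\newtheorem{rem}[thm]{Remark}

\newcommand{\pl}{\mathbb{P}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\Mb}{\overline{M}}

\title{Algebraic Cycles and Motivic Decompositions of Smooth Families over Rationally Connected Bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the variational Hodge conjecture for smooth projective families over
a smooth projective rationally connected base, and show that the homological
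motive of such a family is that of a product. If homologically trivial cycles
on a very general fibre are smash-nilpotent, for instance if its Griffiths
groups are torsion, then all fibres have the same rational Chow motive.
There is no restriction on dimension.
\end{abstract}

\section{Introduction}

Let $\pi\colon X\to B$ be a smooth projective morphism of smooth complex
varieties, with fibres $F_b$. Grothendieck's variational Hodge conjecture
\cite[footnote 13]{Gr} predicts that a global section of $R^{2i}\pi_*\qq$
which is algebraic on one fibre is algebraic on all of them. We first prove
this when $B$ is projective and rationally connected (Thm.~\ref{vhc}).
In fact the class then comes from a cycle on $X$, and for every $b\in B$
there is an isomorphism of homological motives
\begin{equation}\label{homdec}
h_{\hom}(X)\cong h_{\hom}(F_b)\otimes h_{\hom}(B)
\end{equation}
(Thm.~\ref{hommot}). No assumption is made on the fibres.

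We then turn to rational equivalence. The Bloch--Beilinson conjectures
predict that (\ref{homdec}) holds for Chow motives. For $B=\pl^1$ this reads
\begin{equation}\label{chowdec}
h(X)\cong h(F_b)\oplus\bigl(h(F_b)\otimes L\bigr),
\end{equation}
where $L$ is the Lefschetz motive. We do not obtain (\ref{chowdec}) for all
families. We prove it when homologically trivial cycles on a very general
fibre $F$ are smash-nilpotent (Thm.~\ref{chowmot}). Under the same hypothesis
the Chow motive of the fibres is constant over any smooth projective
rationally connected base (Thm.~\ref{chowrc}). The usual lifting of a
homological isomorphism needs a nilpotence statement for correspondences, that
is, for cycles on $F\times F$. Our hypothesis concerns cycles on $F$ alone,
and holds whenever the Griffiths groups of $F$ are torsion.

On the level of cohomology, (\ref{homdec}) is a theorem of Deligne \cite{De}.
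His proof uses the inverse of the Lefschetz operator, which is not known to be
algebraic. The variational Hodge conjecture is known to follow from the
standard conjecture of Lefschetz type \cite{An}, and it holds for classes of
semiregular local complete intersections \cite{Bl}.

The closest earlier work is symplectic. Seidel \cite{Se} attached an
invertible element of quantum cohomology to a Hamiltonian fibration over the
sphere. Lalonde, McDuff and Polterovich \cite{LMP} and McDuff \cite{McD} used
it to split the rational cohomology of such a fibration. The splitting was
made integral by Abouzaid, McLean and Smith \cite{AMS} and extended to other
bases by Bai, Pomerleano and Xu \cite{BPX}; see also Pieloch \cite{Pi} for
the existence of sections. The idea of transporting classes along holomorphic
sections belongs to \cite{Se} and \cite{LMP}, and our homological results
are a short deduction from it.

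What we add is to carry the construction out in Chow groups. There the space
of sections gives a correspondence $T$ with
\begin{equation}\label{diag}
f\circ T+T\circ f=m_S .
\end{equation}
Here $f$ is intersection with a fibre, and $m_S$ is fibrewise quantum
multiplication by a cycle $S$ on $X$ lifting Seidel's element. A decomposition
of the diagonal of $X$ is thereby reduced to the invertibility of a single
element of a commutative ring.

In Section~\ref{quantum} we collect the facts on quantum products that we use.
Section~\ref{sections} proves (\ref{diag}) and a companion formula on a fibre.
Section~\ref{classes} treats the variational Hodge conjecture.
Decompositions (\ref{homdec}) and (\ref{chowdec}) are proved in
Sections~\ref{homological} and~\ref{chow}. The last section lists
unconditional consequences.

\paragraph{Conventions and notation.}
Varieties are complex, and smooth morphisms have connected fibres. Chow groups
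and singular cohomology have rational coefficients. We use contravariant
motives, so that $h(\pl^1)=\mathbf 1\oplus L$. Pull-backs and push-forwards
between smooth projective varieties are regarded as correspondences.
For a vector space $V$ we write $V((q))$ for the space of formal Laurent
series with coefficients in $V$, and we put $\Lambda=\qq((q))$.

\section{Quantum products}\label{quantum}

In this section and the next, $\pi\colon X\to\pl^1$ is a smooth projective
morphism and $H$ is an ample divisor class on $X$. We denote by
$i_t\colon F_t\to X$ the inclusion of a fibre and by $f\in\CH^1(X)$ its class.
We also write $f$ for the correspondence given by intersection with this
class. For all $s,t\in\pl^1$ we have
\begin{equation}\label{basic}
f=i_{t*}\,i_t^*,\qquad i_t^*\,i_{s*}=0 .
\end{equation}
For $s=t$ the second equality holds because the normal bundle of a fibre is
trivial.

\begin{ntt}[Virtual classes]\label{axioms}
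For a smooth projective variety $Y$, the stack $\Mb_{0,m}(Y,\beta)$ of stable
maps has a virtual fundamental class in its rational Chow group \cite{BF}.
By \cite{Be} these classes satisfy the axioms of \cite{BM}. We need the
following consequences.
\begin{itemize}
\item[(i)] (Divisor axiom.) Let $\beta\ne0$, let $D$ be a divisor class, and
let $p$ forget the last marked point. Then
$$p_*\bigl(\ev_{m+1}^*D\cap[\Mb_{0,m+1}(Y,\beta)]^{\vir}\bigr)
=(D\cdot\beta)\,[\Mb_{0,m}(Y,\beta)]^{\vir}.$$
\item[(ii)] (Splitting axiom.) The refined pull-back of
$[\Mb_{0,4}(Y,\beta)]^{\vir}$ to the boundary point $(12|34)$ of $\Mb_{0,4}$
is the image under gluing of
$$\sum_{\beta_1+\beta_2=\beta}\Delta_Y^!\bigl(
[\Mb_{0,\{1,2,\bullet\}}(Y,\beta_1)]^{\vir}\times
[\Mb_{0,\{3,4,\bullet\}}(Y,\beta_2)]^{\vir}\bigr).$$
\item[(iii)] The classes $\ev_*[\Mb_{0,3}(Y,\beta)]^{\vir}\in\CH(Y^3)$ define
a commutative and associative quantum product with unit $1$. These properties
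are equalities of cycle classes on powers of $Y$. In particular they hold for
the multiplication operators regarded as correspondences.
\end{itemize}
Virtual classes also commute with base change in smooth families
\cite[Sect.~7]{BF}.
\end{ntt}

\begin{ntt}[The vertical product]\label{vertical}
Let $X^{[m]}$ be the $m$-th fibre power of $X$ over $\pl^1$. A stable map of
class $\beta$ with $f\cdot\beta=0$ lies in a fibre. Hence we have a class
$$
\mu=\sum_{f\cdot\beta=0}q^{H\cdot\beta}\,\ev_*[\Mb_{0,3}(X,\beta)]^{\vir}
\in\CH(X^{[3]})[[q]].
$$
Put $R=\CH(X)((q))$ and
$$a*b=\pr_{3*}(\mu\cdot\pr_1^*a\cdot\pr_2^*b)\qquad(a,b\in R).$$
This is the value at $Q=0$ of the full quantum product in which $\beta$ has
weight $q^{H\cdot\beta}Q^{f\cdot\beta}$. So $R$ is a commutative
$\Lambda$-algebra, and $\CH(X)[[q]]$ is a subring. Multiplication by $a$ is
given by a correspondence $m_a\in\CH(X\times X)((q))$, and
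$$m_a\,m_b=m_{a*b},\qquad m_1=\id,\qquad m_f=f.$$
The last equality follows from the divisor axiom.

The normal bundle of a fibre has no $H^1$ on a curve of genus zero in that
fibre. Thus for $f\cdot\beta=0$ the absolute virtual class agrees with the
one relative to $\pl^1$. By base change, the restriction $\mu_t$ of $\mu$ to
$F_t^3$ defines the quantum product of $F_t$, with weights $q^{H\cdot\beta}$.
Using the same notation $m$ on $F_t$, we get
\begin{equation}\label{restr}
i_t^*\,m_a=m_{i_t^*a}\,i_t^*,\qquad m_a\,i_{t*}=i_{t*}\,m_{i_t^*a}.
\end{equation}
\end{ntt}

\begin{ntt}[Sections]\label{defST}
Stable maps of degree one over $\pl^1$ give classes
\begin{align*}
S&=\sum_{f\cdot\beta=1}q^{H\cdot\beta}\,\ev_*[\Mb_{0,1}(X,\beta)]^{\vir}
\in\CH(X)[[q]],\\
T&=\sum_{f\cdot\beta=1}q^{H\cdot\beta}\,\ev_*[\Mb_{0,2}(X,\beta)]^{\vir}
\in\CH(X\times X)[[q]].
\end{align*}
We put $S_t=i_t^*S$ and $T_{ts}=i_t^*\,T\,i_{s*}$. Thus $T_{ts}$ is the
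restriction of $T$ to $F_s\times F_t$.
\end{ntt}

\begin{ntt}[Seidel's theorem]\label{seidel}
{\it The cohomology class of $S_t$ is invertible in the quantum cohomology ring
$H^*(F_t)\otimes\Lambda$.}

Indeed, a K\"ahler form in the class $H$ makes $\pi$ a Hamiltonian fibration
over the sphere. Its Seidel element is the restriction to a fibre of the
generating series of one-point invariants in section classes. This element is
a unit: see \cite{Se}, and \cite{McD}, \cite[Sect.~2]{MT} for arbitrary closed
fibres. Algebraic and symplectic Gromov--Witten invariants agree
\cite{LT}, \cite{Si}.

In \cite{MT} sections are weighted by the coupling class and by a grading
variable. We set the latter equal to $1$. The coupling class differs from $H$
by a multiple of $f$, which changes the series by a power of $q$. Finally,
invertibility in a finite-dimensional algebra is unaffected by extending
$\Lambda$ to a Novikov field.
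\end{ntt}

\section{The correspondence of sections}\label{sections}

\begin{prop}\label{homotopy}
We have $fT+Tf=m_S$ in $\CH(X\times X)[[q]]$.
\end{prop}

\begin{proof}
Let $\star$ be the full quantum product of \ref{vertical}, and let $M_a$ be the
correspondence of $\star$-multiplication by $a$. The divisor axiom and the
relation $f^2=0$ give
$$M_f\equiv f+QT,\qquad f\star f\equiv QS\pmod{Q^2}.$$
By associativity, $M_fM_f=M_{f\star f}$. Since $M_S\equiv m_S$ modulo $Q$,
comparing the coefficients of $Q$ gives the result.
\end{proof}

We do not know in advance that $i_t^*$ is onto on Chow groups. The next
formula therefore needs its own proof.

\begin{prop}\label{fibre}
We have $T_{tt}=m_{S_t}$ in $\CH(F_t\times F_t)[[q]]$.
\end{prop}

\begin{proof}
Choose a coordinate on $\pl^1$ with $t=1$, and fix $\beta$ with
$f\cdot\beta=1$. Put $e_j=\pi\circ\ev_j$. Let $V\subset\Mb_{0,4}(X,\beta)$ be
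the fibre of $(e_3,e_4)$ over $(0,\infty)$, and let $v\in\CH(V)$ be the refined
pull-back of the virtual class. By the divisor axiom, forgetting the last two
points takes $v$ to $[\Mb_{0,2}(X,\beta)]^{\vir}$.

Let $V^\circ\subset V$ be the open substack where $e_1\neq0,\infty$. Over
$V^\circ$ the universal curve maps to $\pl^1$ with degree one, and the marked
points $1,3,4$ have distinct images. This map is therefore the stabilization
of the curve with these three markings. It follows that the stabilization
morphism $c\colon V^\circ\to\Mb_{0,4}\cong\pl^1$ is $c=e_2/e_1$, with $c=1$
corresponding to the boundary point $(12|34)$.

The morphisms $(e_1,e_2)$ and $(e_1,c)$ from $V^\circ$ to
$\mathbb G_m\times\pl^1$ differ by an automorphism of the target fixing
$(1,1)$. So they have the same fibre over this point, and the two refined
pull-backs of $v$ to it are equal. The fibre is proper. We push the common
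class forward to $F_t\times F_t$ by $(\ev_1,\ev_2)$ and compute it in two ways.

Using $(e_1,e_2)$, we get the restriction of
$\ev_*[\Mb_{0,2}(X,\beta)]^{\vir}$ to $F_t\times F_t$. This is the contribution
of $\beta$ to $T_{tt}$.

Using $(e_1,c)$, we apply the splitting axiom. The points $3$ and $4$ lie in
different fibres, so only terms with $f\cdot\beta_2=1$ and $f\cdot\beta_1=0$
occur. By the divisor axiom, the second factor, cut by the conditions on $e_3$
and $e_4$, pushes forward under $\ev_\bullet$ to the contribution of $\beta_2$
to $S$. The first factor, cut by $e_1=1$, gives the contribution of $\beta_1$
to $\mu_t$. Summing over $\beta$, we obtain
$$T_{tt}=\pr_{12*}(\mu_t\cdot\pr_3^*S_t)=m_{S_t}.\qedhere$$
\end{proof}

\section{Algebraic classes in a family}\label{classes}

\begin{prop}\label{transport}
Let $X\to\pl^1$ be smooth and projective, and let $s,t\in\pl^1$. Then the
parallel transport $P_{ts}\colon H^*(F_s)\to H^*(F_t)$ is induced by an
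algebraic correspondence of degree zero.
\end{prop}

\begin{proof}
Compose the identity of Proposition~\ref{homotopy} with $i_t^*$. By
(\ref{basic}) and (\ref{restr}) we get
$$T_{ts}\,i_s^*=m_{S_t}\,i_t^* .$$
On cohomology $i_t^*=P_{ts}\,i_s^*$. Moreover $i_s^*$ is onto, because the Leray
spectral sequence degenerates \cite{De} and $\pl^1$ is simply connected. Hence
$$T_{ts}=m_{S_t}P_{ts}\qquad\text{on } H^*(F_s)\otimes\Lambda .$$
By \ref{seidel} the operator $m_{S_t}$ is invertible on cohomology. By the
Cayley--Hamilton theorem its inverse is $p(m_{S_t})$ for a polynomial $p$ over
$\Lambda$. So $P_{ts}$ is the cohomological realization of
$$p(m_{S_t})\,T_{ts}\in\CH(F_s\times F_t)((q)).$$
As $P_{ts}$ does not depend on $q$ and preserves degrees, it is induced by the
degree zero component of the constant term of this series.
\end{proof}

\begin{ntt}\label{rc}
Let $B$ be a smooth projective rationally connected variety. Then $B$ is simply
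connected, and any two of its points lie in the image of a morphism
$\pl^1\to B$ (see \cite[Ch.~4]{Deb}). In particular, for a smooth projective
family over $B$, parallel transport between two fibres does not depend on a
path.
\end{ntt}

\begin{thm}\label{vhc}
Let $\pi\colon X\to B$ be a smooth projective morphism of relative dimension
$d$, with $B$ smooth, projective and rationally connected. Let $F$ be a fibre.
There is a cycle $Z\in\CH^d(F\times X)$ whose restriction to $F\times F_b$
induces parallel transport for every $b\in B$.

Consequently, a section of $R^{2i}\pi_*\qq$ which is algebraic on one fibre is
induced by an element of $\CH^i(X)$, and is algebraic on every fibre.
\end{thm}

\begin{proof}
Parallel transport defines a flat family of classes
$P_b\in H^{2d}(F\times F_b)$. Each $P_b$ is algebraic, by \ref{rc} and
Proposition~\ref{transport}.

Consider pairs $(W,\mathcal Z)$ of the following kind. The variety $W$ is an
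irreducible component of a finite fibre product over $B$ of components of the
relative Hilbert scheme of $d$-dimensional subschemes of $F\times X$. The
family $\mathcal Z$ is a rational linear combination of the universal
subschemes, and its class at each point of $W$ over $b$ is $P_b$. Both classes
are flat, so the last condition holds on all of $W$ if it holds at one point.

There are countably many such pairs, and the images of the varieties $W$ are
closed and cover $B(\cc)$. Hence some $W$ maps onto $B$. Choose a subvariety
$W'\subset W$ which is generically finite over $B$, of degree $n\ge1$. Push
$\mathcal Z|_{W'}$ forward to $F\times X$ and divide by $n$. The resulting
cycle $Z$ restricts to $P_b$ for general $b$, and hence for all $b$ by
flatness.

If the given section is the class of $z\in\CH^i(F)$ on the fibre $F$, then it
is induced by $Z_*z\in\CH^i(X)$.
\end{proof}

\section{Decomposition of homological motives}\label{homological}

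\begin{thm}\label{hommot}
Under the assumptions of Theorem~\ref{vhc} there is an isomorphism
$$h_{\hom}(F)\otimes h_{\hom}(B)\xrightarrow{\ \cong\ }h_{\hom}(X).$$
\end{thm}

\begin{proof}
Let $\varphi$ be the push-forward of $Z$ under the embedding
$$F\times X\to F\times B\times X,\qquad (y,x)\mapsto(y,\pi(x),x).$$
It is a correspondence of degree zero from $F\times B$ to $X$. Up to the usual
sign it takes $a\times c$ to $Z_*(a)\cup\pi^*c$. The classes $Z_*(a)$, for $a$
in a basis of $H^*(F)$, restrict to a basis on every fibre. By the
Leray--Hirsch theorem $\varphi$ is bijective on cohomology.

Since $\dim X=\dim(F\times B)$, the transpose $\varphi^t$ also has degree zero.
It is bijective on cohomology by Poincar\'e duality. Thus $\varphi^t\varphi$
acts invertibly on $H^*(F\times B)$, and its inverse is
$p(\varphi^t\varphi)$ for a polynomial $p$ over $\qq$. The algebraic
correspondence $p(\varphi^t\varphi)\,\varphi^t$ is inverse to $\varphi$ modulo
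homological equivalence.
\end{proof}

\section{Decomposition of Chow motives}\label{chow}

\begin{ntt}\label{propV}
A cycle class $z$ on a smooth projective variety $F$ is {\it smash-nilpotent}
if its exterior power $z^{\times m}$ vanishes in $\CH(F^m)$ for some $m$. We
say that $F$ has {\it property} (V) if every homologically trivial cycle on $F$
is smash-nilpotent. Voevodsky conjectured that this always holds \cite{Vv}.
Cycles algebraically equivalent to zero are smash-nilpotent, by a theorem of
Voevodsky \cite{Vv} and Voisin \cite{Vo}.

Homological triviality can be tested in \'etale cohomology, so (V) depends only
on the abstract scheme $F$. A very general fibre of a family is isomorphic, as
an abstract scheme, to the geometric generic fibre. Thus one of them has (V)
if and only if the other does.
\end{ntt}

We return to a family $X\to\pl^1$ and to the ring $R$ of \ref{vertical}. We
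first show that $S$ is a unit of $R$. Its inverse then turns
Propositions~\ref{homotopy} and~\ref{fibre} into a splitting of $h(X)$.

\begin{lem}\label{nil}
Assume that a very general fibre has property {\rm(V)}. Then every
homologically trivial class $z\in\CH(X)$ is nilpotent in $R$.
\end{lem}

\begin{proof}
Put $z^{[m]}=\pr_1^*z\cdots\pr_m^*z\in\CH(X^{[m]})$. The restriction of $z$ to
the geometric generic fibre is homologically trivial. So, for some $m$, the
class $z^{[m]}$ vanishes on the geometric generic fibre of $X^{[m]}$. As our
coefficients are rational, it vanishes on the generic fibre. By the
localization sequence it is a sum of push-forwards from finitely many closed
fibres.

The class $z^{[2m]}$ is the product of the two flat pull-backs of $z^{[m]}$ to
$X^{[2m]}$. Each factor is a sum of push-forwards from closed fibres. The
projection formula and (\ref{basic}), applied to $X^{[2m]}\to\pl^1$, give
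$z^{[2m]}=0$.

The product $*$ is defined by the correspondence $\mu$ over $\pl^1$. Composing
copies of $\mu$ gives a correspondence from $X^{[2m]}$ to $X$ which takes
$z^{[2m]}$ to the $2m$-th power of $z$ in $R$. This power is therefore zero.
\end{proof}

\begin{prop}\label{unit}
Assume that a very general fibre has property {\rm(V)}. Then $S$ is invertible
in $R$.
\end{prop}

\begin{proof}
By \cite{De} the sequence
$$0\to H^{*-2}(F_t)\xrightarrow{i_{t*}}H^*(X)\xrightarrow{i_t^*}H^*(F_t)\to0$$
is exact. By (\ref{restr}), after tensoring with $\Lambda$ the operator $m_S$
acts on both outer terms as $m_{S_t}$. Hence it is invertible on
$H^*(X)\otimes\Lambda$ by \ref{seidel}. The Cayley--Hamilton theorem gives
$\xi\in\Lambda[S]\subset R$ such that
$$S*\xi=1-\sum_j z_jq^j,$$
where every $z_j\in\CH(X)$ is homologically trivial.

The element $1-\sum_{j>0}z_jq^j$ is invertible in the $q$-adically complete
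ring $\CH(X)[[q]]$. The sum $\sum_{j\le0}z_jq^j$ is finite, so it is nilpotent
by Lemma~\ref{nil} and the commutativity of $R$. Thus $S*\xi$ is a unit, and so
is $S$.
\end{proof}

\begin{thm}\label{chowmot}
Let $X\to\pl^1$ be a smooth projective morphism whose very general fibre has
property {\rm(V)}. Then for all $s,t\in\pl^1$ there are isomorphisms of Chow
motives
$$h(X)\cong h(F_t)\oplus\bigl(h(F_t)\otimes L\bigr),\qquad h(F_s)\cong h(F_t).$$
\end{thm}

\begin{proof}
By Proposition~\ref{unit} the correspondence $m_S$ is invertible. It commutes
with $f=m_f$. Put $U=m_S^{-1}T$. Propositions~\ref{homotopy} and~\ref{fibre},
together with (\ref{restr}), give
$$fU+Uf=\id_X,\qquad i_t^*\,U\,i_{t*}=m_{S_t}^{-1}T_{tt}=\id_{F_t}.$$
Let $\sigma\in\CH^{\dim X-1}(X\times X)$ be the component of degree $-1$ of the
constant term of $U$. Since $f$ and $i_{t*}$ have degree $1$ and do not depend
on $q$, we have
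\begin{equation}\label{sigma}
f\sigma+\sigma f=\id_X,\qquad i_t^*\,\sigma\,i_{t*}=\id_{F_t}
\quad\text{for all } t.
\end{equation}

Consider the morphisms
$$
h(F_t)\oplus\bigl(h(F_t)\otimes L\bigr)
\xrightarrow{\ u=(\sigma i_{t*},\ i_{t*})\ }h(X)
\xrightarrow{\ w=(i_t^*,\ i_t^*\sigma)\ }
h(F_t)\oplus\bigl(h(F_t)\otimes L\bigr).
$$
By (\ref{basic}) and (\ref{sigma}),
$$
uw=\sigma f+f\sigma=\id,\qquad
wu=\begin{pmatrix}\id&0\\ i_t^*\sigma^2i_{t*}&\id\end{pmatrix}.
$$
Both composites are invertible, so $u$ is an isomorphism.

Now put $\rho_{ts}=i_t^*\,\sigma\,i_{s*}\colon h(F_s)\to h(F_t)$. As
$f\,i_{s*}=0$, we get
$$
\rho_{st}\,\rho_{ts}=i_s^*\,\sigma f\sigma\,i_{s*}
=i_s^*\,\sigma(\id-\sigma f)\,i_{s*}=i_s^*\,\sigma\,i_{s*}=\id .
$$
The same holds with $s$ and $t$ exchanged. Hence $\rho_{ts}$ is an isomorphism.
\end{proof}

\begin{thm}\label{chowrc}
Let $X\to B$ be a smooth projective morphism, with $B$ smooth, projective and
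rationally connected. If a very general fibre has property {\rm(V)}, then all
fibres have isomorphic Chow motives.
\end{thm}

\begin{proof}
Property (V) holds for the fibres outside a countable union of proper closed
subsets of $B$. Fix $b_0$ outside this union, and let $b\in B$ be arbitrary. By
\ref{rc} there is a morphism $g\colon\pl^1\to B$ whose image contains $b_0$ and
$b$. The preimage under $g$ of each of the closed subsets is finite. So the
pull-back of $X$ along $g$ satisfies the hypothesis of Theorem~\ref{chowmot},
and $h(F_b)\cong h(F_{b_0})$.
\end{proof}

\begin{rem}
Property (V) is used only to pass from invertibility of $S$ in cohomology to
invertibility in $R$. We do not know how to do this for an arbitrary family.
\end{rem}

\section{Unconditional consequences}

In this section $X\to B$ is a smooth projective morphism to a smooth projective
rationally connected variety.

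\begin{cor}
If the Hodge conjecture holds in codimension $i$ for one fibre, then it holds
in codimension $i$ for every fibre. It holds in codimension $i$ for $X$ if and
only if it does for $F_b\times B$.
\end{cor}

\begin{proof}
An isomorphism of homological motives identifies Hodge classes with Hodge
classes and algebraic classes with algebraic classes. Apply
Proposition~\ref{transport}, together with \ref{rc}, and Theorem~\ref{hommot}.
\end{proof}

\begin{cor}
If the standard conjecture of Lefschetz type holds for one fibre, then it holds
for every fibre. If it also holds for $B$, then it holds for $X$.
\end{cor}

\begin{proof}
For a variety $Y$ of dimension $n$, the conjecture is equivalent to the
existence of algebraic isomorphisms $H^{2n-j}(Y)\to H^j(Y)$ for all $j\le n$,
and it is stable under products \cite[Sect.~2]{Kl}. It therefore depends only
on $h_{\hom}(Y)$, and we conclude as in the previous corollary.
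\end{proof}

\begin{cor}
Suppose that the Griffiths groups of a very general fibre are torsion. Then all
fibres have isomorphic rational Chow motives, and hence isomorphic rational
Chow groups. If $B=\pl^1$, then for every $t$ and every $i$
$$\CH^i(X)\cong\CH^i(F_t)\oplus\CH^{i-1}(F_t).$$
\end{cor}

\begin{proof}
The assumption says that homologically trivial rational cycles on a very
general fibre are algebraically trivial. They are smash-nilpotent by
\ref{propV}, so Theorems~\ref{chowmot} and~\ref{chowrc} apply.
\end{proof}

\end{document}
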